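# Finite-time blowup for whips and closed strings

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that smooth solutions of the inextensible string equations
$$\eta_{tt}=\partial_s(\sigma\eta_s),\qquad |\eta_s|\equiv 1$$
can become singular in finite time, both for a whip and for a closed string. A loop shrinks to a point and leaves a corner. The curvature grows like $(T-t)^{-3/2}$ and the angular velocity like $(T-t)^{-1}$, as Thess, Zikanov and Nepomnyashchy predicted in 1999. Data that blow up in this way are dense in the energy norm, and in three dimensions the singularity can form without the string ever touching itself. The proof combines a self-similar solution in closed form with a gluing theorem for the nonlocal tension.

**Contents.** 1. Introduction and background. 2. The basic equations. 3. Formal solutions. 4. The approximate solution. 5. Bounds for the tension. 6. The energy estimate. 7. Existence of singular solutions. 8. Remarks and open problems. Appendix A. Longer proofs.

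## 1. Introduction and background

### 1.1. Introduction

The position $\eta(t,s)\in\mathbb R^d$ and tension $\sigma(t,s)$ of an inextensible string, free of external forces, satisfy
$$\eta_{tt}=\partial_s(\sigma\eta_s),\qquad |\eta_s|\equiv1,\qquad s\in I. \tag{1.1}$$
For a *whip*, $I=[0,1]$, with $\sigma(t,0)=0$ at the free end and $\eta(t,1)=0$ at the fixed end. For a *closed string*, $I=\mathbb R/\mathbb Z$. Initial data $\eta(0)=\gamma$, $\eta_t(0)=w$ are *admissible* if they are $C^\infty$, satisfy $|\gamma'|\equiv1$ and $\langle\gamma',w'\rangle\equiv0$, and, for the whip, have smooth odd extensions through $s=1$.

Local existence and uniqueness were proved by Preston [9] for the whip and by Iguchi and Takayama [6] for the closed string. Both papers expect singularities to form and give blowup criteria, but leave open whether any smooth solution actually blows up. We show that blowup occurs, by the collapse of a loop, as proposed in [15] and [9].

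The model for the singularity is explicit. For $t\le0$ put $h=-t$, and let $r=r(t,s)$ be the real root of $s=hr+r^3/3$. Then
$$\Gamma=\Big(hr-\tfrac29r^3,\ \tfrac{\sqrt5}{9}(6h+r^2)^{3/2}\Big),\qquad \Sigma=\tfrac32h+\tfrac52r^2 \tag{1.2}$$
solve (1.1) for an infinitely long string in $\mathbb R^2\subset\mathbb R^d$. Call a function *flat* at a point if it is smooth up to that point and vanishes there to infinite order.

**Theorem 1.1.** *Let $d\ge2$ and $0<s_*<1$. For the whip, and for the closed string, there are $T>0$ and a smooth solution of (1.1) on $[0,T)\times I$ with admissible initial data, with positive tension except at the free end, and with the following properties.*

(i) *The solution extends smoothly to $([0,T]\times I)\setminus\{(T,s_*)\}$, and the differences*
$$\eta_s(t,s)-\Gamma_s(t-T,s-s_*),\qquad \sigma(t,s)-\Sigma(t-T,s-s_*)$$
*are flat at $(T,s_*)$. The curve $\eta(T,\cdot)$ has a corner at $s_*$, where its two unit tangents have inner product $-1/9$.*

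(ii) *For an absolute constant $\omega_*>0$,*
$$\lim_{t\to T}(T-t)^{3/2}\sup_s|\eta_{ss}|=\sqrt{10/3},\qquad \lim_{t\to T}(T-t)\sup_s|\eta_{st}|=\omega_*.$$

(iii) *If $d\ge3$, the solution can be chosen so that $\eta(t,\cdot)$ is injective for every $t\in[0,T]$.*

These singularities can be produced near any configuration and any velocity.

**Theorem 1.2.** *Let $(\gamma,w)$ be admissible, let $0<s_*<1$, and let $\kappa>0$. There is a solution as in Theorem 1.1(i)–(ii) with $T<\kappa$ and*
$$\|\eta(0)-\gamma\|_{H^1}+\|\eta_t(0)-w\|_{L^\infty}<\kappa .$$

The solution (1.2) has infinite length and infinite energy. It cannot simply be cut off, because the tension transmits a change at the ends instantly to the loop. We instead design the rest of the string so that it supplies the tension the loop needs, to infinite order at $t=T$. This imposes infinitely many conditions. We meet them by inserting pairs of short wave pulses travelling in opposite directions, the $k$th generation of which adjusts the $k$th time derivative of the tension. The remaining error decays faster than any power of $T-t$, and we remove it by solving backward from the singular time.

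Section 2 rewrites the equations on a closed manifold and verifies (1.2). Section 3 contains the gluing theorem, which is used in Section 4 to build an approximate solution. Sections 5 and 6 estimate the difference between this and a true solution. The theorems are proved in Section 7, and Section 8 discusses what remains open. Three longer arguments are in the Appendix.

### 1.2. Background

Reeken [11] proved local existence for an infinite hanging string near equilibrium. Preston [9] treated the finite whip with arbitrary data, and studied its motion as a geodesic flow in [10]. Iguchi and Takayama treated the finite hanging string with gravity [5], as well as the closed string [6]. Şengül and Vorotnikov [12] constructed generalized Young measure solutions. For the mechanics of real whips see McMillen and Goriely [7].

Thess, Zikanov and Nepomnyashchy [15] proposed the closed string as an analogue of the three-dimensional Euler equations, with angular velocity in the role of vorticity. The self-similar collapse of a loop and the two exponents in Theorem 1.1 are their numerical discovery. Cross [3] gives further simulations. We have not found the closed form (1.2) in the literature. The function $r$ in it is, up to sign, the classical profile of shock formation for Burgers' equation [4].

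Constructing a singular solution backward in time by compactness goes back to Merle [8]. Approximate solutions of high or infinite order are used in this way in [1] and [13], among other works. The four-dimensional form of the equations and the use of tension-weighted energies are adapted from [9].

## 2. The basic equations

### 2.1. The equations for the tangent

The tangent $u=\eta_s$ satisfies $u_{tt}=(\sigma u)_{ss}$. When $|u|\equiv1$, taking the inner product with $u$ shows that this is equivalent to
$$u_{tt}=\sigma u_{ss}+2\sigma_su_s+Qu,\qquad \sigma_{ss}=Q,\qquad\text{where } Q=\sigma|u_s|^2-|u_t|^2. \tag{2.1}$$
For any solution of (2.1), the function $g=|u|^2-1$ satisfies
$$g_{tt}=\sigma g_{ss}+2\sigma_sg_s+2Qg. \tag{2.2}$$
So it suffices to impose $|u|=1$ and $\langle u,u_t\rangle=0$ at one time.

### 2.2. Removing the endpoints

Preston observed that the degeneracy at the free end disappears in four dimensions [9, Proposition 6.2]. The following variant also removes the fixed end.

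For the whip, let $M$ be the unit sphere $S^4\subset\mathbb R^5$, and set $s=1-x_5$, $\rho=s(2-s)$, $\mu=2$. A function on $M$ is *symmetric* if it depends only on $s$ and is even about $s=1$. By Whitney's theorem on even functions [16], a smooth symmetric function is smooth in $s\in[0,2]$, and its $C^k$ norm in $s$ is bounded by its $C^{2k}(M)$ norm. For the closed string, let $M=\mathbb R/\mathbb Z$, $\rho=1$, $\mu=0$, and call every function symmetric.

In both cases symmetric functions satisfy $\Delta f=\rho f_{ss}+2\rho_sf_s$ and $\nabla f\cdot\nabla g=\rho f_sg_s$. With $\sigma=\rho\alpha$, the system (2.1) becomes
$$\Box_\alpha u=Qu,\qquad L_u\alpha=|u_t|^2, \tag{2.3}$$
where
$$\Box_\alpha=\partial_t^2-\alpha\Delta-2\nabla\alpha\cdot\nabla,\qquad L_u=-\Delta+\mu+|\nabla u|^2,\qquad Q=\alpha|\nabla u|^2-|u_t|^2 .$$

Let $Y_i$ be the standard rotation fields on $S^4$, or the single field $\partial_s$ on the circle. They commute with $\Delta=\sum Y_i^2$, and $\nabla f\cdot\nabla g=\sum Y_if\,Y_ig$. We write $Y^m$ for any product of $m$ of them, and $\|\cdot\|$ for the $L^2(M)$ norm. We use the embedding $H^3(M)\subset L^\infty$ and Moser's inequality [14, Chapter 13]:
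$$\|Y^{a_1}f_1\cdots Y^{a_j}f_j\|\lesssim\sum_i\|f_i\|_{H^m}\prod_{l\ne i}\|f_l\|_{L^\infty}\qquad(a_1+\dots+a_j\le m). \tag{2.4}$$

**Lemma 2.1.** *Let smooth data $(u,u_t)$ be given at one time, with $\int_M(\mu+|\nabla u|^2)>0$ and $\alpha=L_u^{-1}|u_t|^2>0$. Then (2.3) has a unique smooth local solution. It continues, in either time direction, as long as $\|u\|_{H^6}+\|u_t\|_{H^5}$ stays bounded and both $\min\alpha$ and $\int_M(\mu+|\nabla u|^2)$ stay away from zero. Symmetry and the constraints $|u|=1$, $\langle u,u_t\rangle=0$ are preserved.*

*Proof.* While these three quantities are controlled, $L_u$ is uniformly invertible. Elliptic regularity and (2.4) give
$$\|\alpha\|_{H^{m+2}}\lesssim1+\|u\|_{H^{m+1}}+\|u_t\|_{H^m},\qquad \|\alpha_t\|_{L^\infty}\lesssim1+\|u_{tt}\|_{H^2}.$$
Under the same bounds, $(u,u_t)\mapsto\alpha$ is Lipschitz from $H^1\times L^2$ to $H^2$.

The standard iteration for quasilinear wave equations [14, Chapter 16] therefore applies, with $\alpha$ and $Qu$ computed from the previous iterate. For short times it is bounded in $H^6\times H^5$ and contracts in $H^1\times L^2$. The higher energies obey linear differential inequalities, which gives smoothness and the continuation criterion. Symmetry is preserved by uniqueness, and the constraints by (2.2), which on $M$ reads $\Box_\alpha g=2Qg$. ∎

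### 2.3. The self-similar loop

**Proposition 2.2.** *The pair (1.2) is smooth on $\{t\le0\}\setminus\{(0,0)\}$ and solves (1.1) there.*

*Proof.* Put $J=h+r^2$ and $N=6h+r^2$. Since $\partial s/\partial r=J>0$, we may use $(h,r)$ as coordinates, with
$$\partial_s=J^{-1}\partial_r,\qquad \partial_t=-\partial_h+rJ^{-1}\partial_r.$$
The tangent is
$$U:=\Gamma_s=J^{-1}\Big(h-\tfrac23r^2,\ \tfrac{\sqrt5}3r\sqrt N\Big).$$
It has length one because $(h-\frac23r^2)^2+\frac59r^2N=J^2$.

For any $f$ we have $Jf_t=-(Jf)_h+(rf)_r$. Using this and $\Sigma-r^2=\frac32J$, we obtain
$$J\big(f_{tt}-(\Sigma f_s)_s\big)=Jf_{hh}-2rf_{hr}-\tfrac32f_{rr}. \tag{2.5}$$
For $f=hr-\frac29r^3$ the right side is $-2r+2r=0$. For $f=N^{3/2}$ it is
$$N^{-1/2}\big(27J-18r^2-\tfrac92(N+r^2)\big)=0.\qquad∎$$

Under $(t,s)\mapsto(\lambda t,\lambda^{3/2}s)$, the function $U$ is invariant and $\Sigma$ is multiplied by $\lambda$. Hence
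$$\Sigma\simeq h+|s|^{2/3},\qquad |\partial_t^i\partial_s^kU|\lesssim\Sigma^{-i-3k/2},\qquad |\partial_t^i\partial_s^k\Sigma|\lesssim\Sigma^{1-i-3k/2}. \tag{2.6}$$
Differentiating $U$, and using $hU_t=\frac32sU_s$, gives
$$|U_s|=\frac{2\sqrt5\,h}{J^2\sqrt N},\qquad |U_t|=\frac{\sqrt5\,|r|(3h+r^2)}{J^2\sqrt N}. \tag{2.7}$$
Thus $\sup_s|U_s|=\sqrt{10/3}\,h^{-3/2}$ and $\sup_s|U_t|=\omega_*h^{-1}$, where $\omega_*\approx0.97$.

At $t=0$ we have $U=(-\frac23,\pm\frac{\sqrt5}3)$ for $\pm s>0$, so the curve consists of two distinct rays. For $t<0$ it has exactly one double point, at $r=\pm\sqrt{9h/2}$, because the second component of $\Gamma$ is an increasing function of $|r|$ and the first is odd.

## 3. Formal solutions

### 3.1. States and jets

A *state* on an interval is a smooth pair $X=(u_0,u_1)$ with $|u_0|=1$ and $\langle u_0,u_1\rangle=0$. A *formal solution* with state $X$ is a pair of power series
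$$u=\sum_{k\ge0}u_k(s)\frac{t^k}{k!},\qquad \sigma=\sum_{k\ge0}\sigma_k(s)\frac{t^k}{k!}$$
with smooth coefficients that satisfies (2.1) term by term. By (2.2) it also satisfies $|u|^2=1$. Its *jet* at $s$ is the sequence of vectors $c_k(s)=(\sigma_k(s),\sigma_k'(s))\in\mathbb R^2$.

The equations for the coefficients have the form
$$\sigma_k''-|u_0'|^2\sigma_k=P_k,\qquad u_{k+2}=\tilde P_k. \tag{3.1}$$
Here $P_k$ is a polynomial in $u_0,\dots,u_{k+1},\sigma_0,\dots,\sigma_{k-1}$ and their derivatives, and $\tilde P_k$ is a polynomial that may also involve $\sigma_k$ and $\sigma_k'$. We can solve successively for $\sigma_0,u_2,\sigma_1,u_3,\dots$, and only linear differential equations occur. This has three consequences.

- A state and an arbitrary jet at one point $s_0$ determine a unique formal solution on the whole interval.
- Each coefficient depends continuously on the state (in $C^\infty$), on $s_0$, and on finitely many $c_j(s_0)$. If these depend smoothly on parameters, so does the coefficient.
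- If $\mathcal T(s,s_0)$ is the transfer matrix of $y''=|u_0'|^2y$, then
$$c_k(s)=\mathcal T(s,s_0)c_k(s_0)+\big(\text{a function of the state and of }c_j(s_0),\ j<k\big). \tag{3.2}$$

### 3.2. Two ways to perturb a state

The first perturbation changes one entry of the jet by a prescribed amount, while hardly affecting the earlier entries.

**Lemma 3.1.** *Consider a formal solution near $p$, with state $X$, jet $(c_j)$, and $\sigma_0(p)>0$. Fix $k\ge0$. For small $\varepsilon>0$ there are states $X^{\varepsilon,z}$, depending smoothly on $z\in\mathbb R$ and equal to $X$ for $|s-p|\ge\varepsilon$, for which the following hold as $\varepsilon\to0$, uniformly for bounded $z$.*

(a) *$X^{\varepsilon,z}\to X$ in $L^\infty\times L^1$, and also in $C^m$ if $2m+1<k$.*

(b) *Let $(\tilde c_j)$ be the jet of the formal solution with state $X^{\varepsilon,z}$ that agrees with the given one for $s\le p-\varepsilon$. Then*
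$$\tilde c_j(p+\varepsilon)\to c_j(p)\quad(j<k),\qquad \tilde c_k(p+\varepsilon)\to c_k(p)+(0,z).$$

*The same holds with left and right interchanged.*

*Proof.* We insert two crossing pulses of width $\varepsilon$ and amplitude $\delta$. Their interaction changes $\partial_t^j\sigma_s$ by an amount of order $\delta^2\varepsilon^{-j-1}$, so we take $\delta^2=\varepsilon^{k+1}$. The details are in Appendix A.1. ∎

The second perturbation is needed to keep a closed string closed.

**Lemma 3.2.** *Let $X$ be a state with $u_0$ nonconstant on an open interval $I'$. There is a smooth family of states $X(z)$, for $z$ near $0$ in $\mathbb R^{2d}$, equal to $X$ outside a fixed compact subset of $I'$, with $X(0)=X$ and $\int (X(z)-X)\,ds=z$.*

*Proof.* Let $\Omega,\Omega'$ be smooth functions with compact support in $I'$, whose values are skew matrices. Then $(e^{\Omega}u_0,\ e^{\Omega}(u_1+\Omega'u_0))$ is a state. The differential of its integral at $\Omega=\Omega'=0$ is
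$$(\Omega,\Omega')\mapsto\Big(\int\Omega u_0,\ \int\Omega u_1+\int\Omega'u_0\Big).$$
A vector orthogonal to every $\int\Omega u_0$ is parallel to $u_0(s)$ for all $s\in I'$, and so is zero. Hence the differential is onto. Apply the inverse function theorem on a suitable subspace of dimension $2d$. ∎

### 3.3. The gluing theorem

**Theorem 3.3.** *Let $X$ be a state on $[a,b]$, and let $\kappa>0$. Let $(c_k^a)$ and $(c_k^b)$ be any sequences in $\mathbb R^2$ such that $c_0^a$ and $c_0^b$ have positive first components. Then there is a formal solution on $[a,b]$ with $\sigma_0>0$ and with these jets at $a$ and $b$. Its state equals $X$ near $a$ and $b$, and is within $\kappa$ of $X$ in $L^\infty\times L^1$. If $u_0$ is nonconstant, the new state can be chosen with the same integral as $X$.*

*Proof.* Every state $Z$ has a *left solution*, with jet $(c_k^a)$ at $a$, and a *right solution*, with jet $(c_k^b)$ at $b$. Choose
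$$a<a'<p_0<s_0<q_0<b'<b$$
so that the left solution of $X$ has $\sigma_0>0$ on $[a,p_0]$ and its right solution has $\sigma_0>0$ on $[q_0,b]$. Choose strictly monotone sequences $p_k\downarrow a'$ and $q_k\uparrow b'$. We seek a common zero of the continuous maps
$$\Phi_k(Z)=c_k^{\rm left}(s_0)-c_k^{\rm right}(s_0)\quad(k\ge0),\qquad \Phi_{-1}(Z)=\int_a^b(Z-X)\,ds .$$

If the integral is to be preserved, we may assume that $u_0$ is nonconstant on $(p_0,q_0)$. Let $X_{-1}(z_{-1})$ be the family of Lemma 3.2 on that interval. Restrict it to a closed ball $B_{-1}$ about $0$, of radius $\nu_{-1}$, on which it stays within $\kappa/2$ of $X$. Let $A_{-1}$ be the identity matrix. If the integral need not be preserved, set $X_{-1}=X$ and omit the parameter and the condition of index $-1$.

We construct inductively closed discs $B_k\subset\mathbb R^2$ about $0$, of radii $\nu_k$, and continuous families of states $X_k(z)$, where
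$$z=(z_{-1},\dots,z_k)\in\mathcal B_k=B_{-1}\times\dots\times B_k.$$
The family $X_k$ will equal $X$ outside a compact subset of $(p_{k+1},q_{k+1})$. We also construct invertible matrices $A_k$, continuous on $\mathcal B_{k-1}$, such that
$$\big|z_j-A_j^{-1}\Phi_j(X_k(z))\big|<\nu_j\qquad\text{for all }j\le k,\ z\in\mathcal B_k. \tag{3.3}$$
For $k=-1$ the left side is zero.

Suppose $X_{k-1}$ has been constructed. Near $p_k$ its left solution is that of $X$, and near $q_k$ its right solution is that of $X$. Define $X_k$ by making the perturbation of Lemma 3.1 at $p_k$ and its mirror image at $q_k$, with the two components of $z_k$ as parameters. By that lemma and (3.2), as $\varepsilon\to0$,
$$\Phi_j(X_k)\to\Phi_j(X_{k-1})\quad(j<k),\qquad \Phi_k(X_k)\to\Phi_k(X_{k-1})+A_kz_k,$$
uniformly on compact sets of parameters. The columns of $A_k$ are $\mathcal T(s_0,p_k)(0,1)$ and $-\mathcal T(s_0,q_k)(0,1)$, computed with the state $X_{k-1}$.

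If these columns were dependent, some nonzero solution of $y''=|u_0'|^2y$ would vanish at both $p_k$ and $q_k$. Multiplying by $y$ and integrating shows that this is impossible. So $A_k$ is invertible, and we may choose
$$\nu_k>\max_{\mathcal B_{k-1}}\big|A_k^{-1}\Phi_k(X_{k-1})\big|.$$
Then (3.3) holds for all small $\varepsilon$. Fix $\varepsilon$ so small that the support condition holds too, and that $X_k-X_{k-1}$ has norm at most $2^{-k-2}\kappa$ in $L^\infty\times L^1$ and in each $C^m$ with $2m+1<k$. This completes the induction.

By (3.3), the map $z\mapsto\big(z_j-A_j^{-1}\Phi_j(X_k(z))\big)_{j\le k}$ sends $\mathcal B_k$ to itself. Brouwer's theorem gives a fixed point $z^{(k)}$. The state $Z_k=X_k(z^{(k)})$ then satisfies $\Phi_j(Z_k)=0$ for all $j\le k$.

The sequence $Z_k$ is bounded in every $C^m$, because $X_{2m+1}$ is bounded on its compact parameter set and the later increments are summable. A subsequence converges in $C^\infty$ to a state $Z$ with $\Phi_j(Z)=0$ for all $j$. It equals $X$ outside $(a',b')$ and is within $\kappa$ of $X$. Its left and right solutions have the same jet at $s_0$, so they coincide.

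Finally, $-\sigma_0''+|u_0'|^2\sigma_0=|u_1|^2\ge0$, and $\sigma_0$ is positive at $a$ and $b$. The strong maximum principle gives $\sigma_0>0$. ∎

## 4. The approximate solution

From now on the singular time is $t=0$, and $U,\Sigma$ are evaluated at $(t,s-s_*)$. Let $U_k,\Sigma_k$ be their $k$th time derivatives at $t=0$. On each side of $s_*$ these are constant multiples of powers of $|s-s_*|$. In particular $U_0'=0$, and $|U_1|\simeq|s-s_*|^{-2/3}$ is integrable.

**Definition 4.1.** A *terminal state* is a state $X=(u_0,u_1)$ on $I\setminus\{s_*\}$ such that $X-(U_0,U_1)$ is flat at $s_*$. For the whip we also require $u_0'=u_1=0$ near both endpoints. For the closed string we require $\int_IX\,ds=0$.

We write $O(h^\infty)$ for a quantity bounded by $C_Nh^N$ for every $N$.

**Proposition 4.2.** *Let $X$ be a terminal state and let $\kappa>0$. There is a terminal state $\tilde X$, equal to $X$ near $s_*$ and within $\kappa$ of $X$ in $L^\infty\times L^1$, for which the following holds. For some $h_1>0$ there are symmetric functions $\bar u,\bar\alpha$ on $[-h_1,0]\times M$, smooth except over the point $(0,s_*)$, such that:*

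(a) *$|\bar u|=1$ and $(\bar u,\bar u_t)|_{t=0}=\tilde X$. Both $\bar u-U$ and $\rho\bar\alpha-\Sigma$ are flat at $(0,s_*)$.*

(b) *With $\bar Q=\bar\alpha|\nabla\bar u|^2-|\bar u_t|^2$, the errors*
$$F=\Box_{\bar\alpha}\bar u-\bar Q\bar u,\qquad G=L_{\bar u}\bar\alpha-|\bar u_t|^2$$
*and all their derivatives are uniformly $O(h^\infty)$.*

(c) *For all $i,k\ge0$,*
$$h\lesssim\bar\alpha\lesssim1,\qquad |\partial_t^iY^k\bar u|\lesssim\bar\alpha^{-i-3k/2},\qquad |\partial_t^iY^k\bar\alpha|\lesssim\bar\alpha^{1-i-3k/2}. \tag{4.1}$$

(d) *For symmetric $f$, uniformly in $0<h\le h_1$,*
$$\int_M\bar\alpha^{-3}f^2\lesssim\int_M|\nabla f|^2+|\nabla\bar u|^2f^2. \tag{4.2}$$

*Proof.* We first construct a formal solution on a punctured neighbourhood of $s_*$, with state $X$, for which all $u_k-U_k$ and $\sigma_k-\Sigma_k$ are flat. We follow the recursion (3.1). Since $U_0'=0$, the difference $y=\sigma_k-\Sigma_k$ must solve
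$$y''-|u_0'|^2y=|u_0'|^2\Sigma_k+P_k[u,\sigma]-P_k[U,\Sigma].$$
A flat function times a power of $|s-s_*|$ is flat. So the potential is flat, and by induction so is the right side. The solution with zero Cauchy data at $s_*$ is then flat, and hence so is $u_{k+2}-U_{k+2}$.

Choose a small $\ell>0$ with $\sigma_0>0$ for $0<|s-s_*|\le\ell$.

- For the closed string, apply Theorem 3.3 on $[s_*+\ell,s_*+1-\ell]$, with the jets just constructed, preserving the integral. This is allowed because $u_0$ takes different values at the two ends.
- For the whip, use the exact solution $u=u_0$, $\sigma=s$ near $[0,\ell]$, and the exact solution $u=u_0$, $\sigma=1$ near $[1-\ell,1]$. Apply Theorem 3.3, with $\kappa/2$, on each of the two remaining intervals.

At each junction the states agree nearby and the jets agree, so the pieces join smoothly by uniqueness. We obtain a formal solution $(u,\sigma)$ on $I\setminus\{s_*\}$ with $\sigma_0/\rho>0$. Let $\tilde X$ be its state.

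Let $\chi(s)$ be a cutoff equal to $1$ near $s_*$ and supported in $|s-s_*|<\ell$. The coefficients of the series $u-\chi U$ and $(\sigma-\chi\Sigma)/\rho$ define smooth symmetric functions on $M$, flat at $s_*$. By Borel's lemma these series are the Taylor series at $t=0$ of smooth symmetric functions $\hat u,\hat\alpha$, which are then flat at $(0,s_*)$. For small $h$, set
$$\bar u=\frac{\chi U+\hat u}{|\chi U+\hat u|},\qquad \bar\alpha=\frac{\chi\Sigma}{\rho}+\hat\alpha .$$
The normalization does not change the Taylor series, since $|u|^2=1$ formally. Properties (a) and (c) follow from (2.6), if $h_1$ is small.

By Proposition 2.2 and (2.6), $F$ and $G$ are flat at $(0,s_*)$. They are smooth elsewhere, so all their derivatives are bounded. Their Taylor series at $t=0$ vanish, and Taylor's formula gives (b).

For (d), put $x=s-s_*$ and $b=h^{3/2}$. Near $s_*$ we have $\bar\alpha^{-3}\simeq(b+|x|)^{-2}$. By (2.7), $|\nabla\bar u|\gtrsim b^{-1}$ for $|x|\le b$. Therefore
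$$b^{-1}f(s_*)^2\lesssim\int_{|x|\le b}\big(f_s^2+b^{-2}f^2\big)\,ds$$
is bounded by the right side of (4.2). Now use $\int(b+|x|)^{-2}dx\le2/b$ and Hardy's inequality
$$\int_{|x|\le\ell}x^{-2}\big(f-f(s_*)\big)^2ds\le4\int_{|x|\le\ell}f_s^2\,ds.$$
These bound the part of the left side of (4.2) with $|x|\le\ell$. Elsewhere $\bar\alpha\simeq1$, and Poincaré's inequality on $M$ bounds the rest. ∎

## 5. Bounds for the tension

Let $(u,\alpha)$ be a smooth symmetric solution of (2.3) on a time interval contained in $[-h_1,0)$. Put
$$\phi=u-\bar u,\qquad \beta=\alpha-\bar\alpha,\qquad \mathcal N_m=\|\phi\|_{H^{m+1}}+\|\phi_t\|_{H^m}.$$
Subtracting the equations gives
$$L_u\beta=R-G,\qquad\text{where } R=\langle u_t+\bar u_t,\phi_t\rangle-\bar\alpha\langle\nabla u+\nabla\bar u,\nabla\phi\rangle, \tag{5.1}$$
$$\Box_\alpha\phi=S:=\beta\Delta\bar u+2\nabla\beta\cdot\nabla\bar u+\bar Q\phi+(\beta|\nabla u|^2-R)u-F. \tag{5.2}$$

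We write $A\preceq B$ if $A\le Ch^{-C}B+O(h^\infty)$. Constants may depend on $\bar u,\bar\alpha$ and on the number of derivatives, but never on the solution or its time interval.

**Lemma 5.1.** *If $h_1$ is small and $\mathcal N_5\le h$, then*
$$\|\nabla\beta\|+\|\bar\alpha^{-3/2}\beta\|\lesssim\|\bar\alpha^{3/2}R\|+O(h^\infty). \tag{5.3}$$
*Moreover $\|\beta\|_{H^{m+2}}\preceq\mathcal N_m$ for all $m\ge0$, and $\|\beta_t\|_{H^4}\preceq\mathcal N_5$.*

*Proof.* We have $\|\phi\|_{C^3}+\|\phi_t\|_{C^2}\lesssim h$, so $|\nabla\bar u|^2\le2|\nabla u|^2+Ch^2$. For small $h$ the last term can be absorbed in (4.2). Hence, for symmetric $f$,
$$\|\nabla f\|^2+\|\bar\alpha^{-3/2}f\|^2\lesssim\int_MfL_uf. \tag{5.4}$$
By Cauchy–Schwarz this gives (5.3), and also $\|f\|_{H^1}\lesssim\|L_uf\|$.

The potential $V=\mu+|\nabla u|^2$ has $C^2$ norm at most $Ch^{-C}$. Two applications of elliptic regularity give
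$$\|f\|_{H^4}\le Ch^{-C}\|L_uf\|_{H^2}. \tag{5.5}$$
By (2.4) and (4.1), $\|R\|_{H^m}\preceq\mathcal N_m$. In particular $\|\beta\|_{L^\infty}\preceq1$. Expanding $V$ in terms of $\bar u$ and $\phi$, we then get $\|V\beta\|_{H^m}\preceq\|\beta\|_{H^m}+\mathcal N_m$. So (5.1) yields
$$\|\beta\|_{H^{m+2}}\preceq\|\beta\|_{H^m}+\mathcal N_m.$$
The bounds on $\beta$ follow by induction, starting from $\|\beta\|_{H^1}\preceq\mathcal N_0$.

Since $H^4$ is an algebra, (5.2) now gives $\|\phi_{tt}\|_{H^4}\preceq\mathcal N_5$. The right side of $L_u\beta_t=R_t-G_t-V_t\beta$ is therefore $\preceq\mathcal N_5$ in $H^2$. Apply (5.5). ∎

By this lemma we can fix $K\ge1$, and decrease $h_1$, so that $\mathcal N_5\le h^K$ implies $\|\beta\|_{C^2}+\|\beta_t\|_{L^\infty}\le h^2$. Together with (4.1), this gives
$$\alpha\simeq\bar\alpha\gtrsim h,\quad |\alpha_t|\lesssim1,\quad |\nabla\alpha|\lesssim\alpha^{-1/2},\quad |u_t|\lesssim\alpha^{-1},\quad |\nabla u|\lesssim\alpha^{-3/2}. \tag{5.6}$$

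## 6. The energy estimate

Define
$$\mathcal E[\psi]^2=\int_M\alpha|\psi_t|^2+\alpha^2|\nabla\psi|^2+h^{-2}\alpha|\psi|^2,\qquad \mathcal E_m^2=\sum\mathcal E[Y^m\phi]^2,$$
where the sum is over all products of $m$ fields. Set $\mathcal N_{-1}=0$.

**Theorem 6.1.** *While $\mathcal N_5\le h^K$, we have for every $m\ge0$*
$$\Big|\frac{d}{dt}\mathcal E_m^2\Big|\le\frac{C_m}{h}\mathcal E_m^2+C_mh^{-C_m}\mathcal N_{m-1}^2+O(h^\infty). \tag{6.1}$$

*Proof.* The point is that the first coefficient is no worse than a multiple of $1/h$. For $m=0$ this comes from (5.3). For $m\ge1$ the nonlocal terms are of lower order. The details are in Appendix A.2. ∎

**Corollary 6.2.** *Suppose that $\mathcal N_5\le h^K$ on $[t',t'']\subset[-h_1,0)$, and that $\phi=\phi_t=0$ at $t''$. Then $\mathcal N_m\le C_{m,N}h^N$ on $[t',t'']$ for all $m$ and $N$, with constants independent of $t'$ and $t''$.*

*Proof.* Suppose inductively that $\mathcal E_j=O(h^\infty)$ for $j<m$. Since $\mathcal N_{m-1}\preceq\sum_{j<m}\mathcal E_j$, the last two terms of (6.1) are $O(h^\infty)$. Integrating backward from $t''$ gives, for $N\ge C_m$,
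$$\mathcal E_m^2\lesssim\int_{|t''|}^h(h/x)^{C_m}x^N\,dx\le h^{N+1}.$$
Thus every $\mathcal E_m$, and hence every $\mathcal N_m$, is $O(h^\infty)$. ∎

## 7. Existence of singular solutions

**Theorem 7.1.** *Let $X$ be a terminal state and let $\kappa>0$. There is a smooth solution of (1.1) on some $[-h_0,0)\times I$ which, after a shift of time, is as in Theorem 1.1(i)–(ii). Its data at every time are admissible. As $t\to0$, the pair $(\eta_s,\eta_{st})$ converges in $L^2\times L^1$ to a terminal state $\tilde X$ that equals $X$ near $s_*$ and is within $\kappa$ of $X$ in $L^\infty\times L^1$.*

*Proof.* Take $\tilde X,\bar u,\bar\alpha$ from Proposition 4.2, and let $t_n\uparrow0$. For the data $(\bar u,\bar u_t)$ at time $t_n$, the second equation of (2.3) gives $\alpha=\bar\alpha-L_{\bar u}^{-1}G$. This is positive for large $n$, by (5.5) with $u=\bar u$. Lemma 2.1 gives a symmetric solution $(u^n,\alpha^n)$ backward from $t_n$, with $|u^n|=1$.

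As long as $\mathcal N_5\le h^K$, Corollary 6.2 improves this to $\mathcal N_5\le Ch^{K+1}$, with $C$ independent of $n$. During that time (5.6), and (5.4) with $f=1$, verify the continuation criterion of Lemma 2.1. So with $h_0=\min(h_1,1/(2C))$, each solution exists on $[-h_0,t_n]$ and satisfies the bounds of Corollary 6.2 there.

The equations also bound $u^n_{tt}$ in every $H^m$, locally uniformly in $t<0$. By Arzelà–Ascoli, a subsequence converges to a smooth symmetric solution $(u,\alpha)$ on $[-h_0,0)$, with $|u|=1$ and $\alpha\simeq\bar\alpha$.

For this solution $\phi$, $\phi_t$ and $\beta$ are $O(h^\infty)$ in every $H^m$. The estimate (5.5) then holds at every order of regularity. Differentiating (5.1) and (5.2) in $t$ shows inductively that all time derivatives of $\phi$ and $\beta$ are $O(h^\infty)$ as well. Thus $u$ and $\sigma=\rho\alpha$ have the behaviour stated in Theorem 1.1(i), and (ii) follows from (2.7). Since $|u_t|\lesssim|s-s_*|^{-2/3}$, dominated convergence gives $(u,u_t)\to\tilde X$ in $L^2\times L^1$.

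It remains to recover $\eta$ from $u_{tt}=(\sigma u)_{ss}$. For the whip, put $\eta=-\int_s^1u\,dx$. Since $u$ and $\sigma$ are even about $s=1$, the curve $\eta$ is odd there and $(\sigma u)_s(t,1)=0$. Hence $\eta_{tt}=(\sigma\eta_s)_s$. Also $\sigma(t,0)=0$, because $\rho(0)=0$.

For the closed string, $\int_Iu\,ds$ is an affine function of $t$. It and its derivative tend to zero as $t\to0$, because $\int_I\tilde X\,ds=0$. So it vanishes identically, and $u$ has a periodic primitive $\eta$ of mean zero. Then $\eta_{tt}-(\sigma\eta_s)_s$ is independent of $s$ and has mean zero, so it vanishes. ∎

*Proof of Theorem 1.2.* For small $\ell$, replace the state $(\gamma',w')$ by $(U_0,U_1)$ on $0<|s-s_*|\le\ell$. On $\ell\le|s-s_*|\le2\ell$, interpolate by cutting $u_1$ off to zero from both sides and turning $u_0$ along a path in $S^{d-1}$ where $u_1=0$. For the whip, arrange in the same way that $u_0'=u_1=0$ near the endpoints. As $\ell\to0$, the resulting states converge to $(\gamma',w')$ in $L^2\times L^1$.

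For the closed string, their integrals therefore tend to zero. We make them exactly zero by Lemma 3.2, applied on a fixed interval away from $s_*$ on which $\gamma'$ is nonconstant.

So in both cases there are terminal states arbitrarily close to $(\gamma',w')$ in $L^2\times L^1$. Apply Theorem 7.1 to one of them, and take as the new initial time a time sufficiently close to the singular one. For the closed string, add the uniform motion $\int_I\gamma+t\int_Iw$. Integrating in $s$ gives the required closeness in $H^1\times L^\infty$. ∎

*Proof of Theorem 1.1.* Parts (i) and (ii) follow from Theorem 1.2. For (iii), we choose a terminal state whose two arms leave the plane of (1.2) on opposite sides, by a flat amount. This keeps the two strands of the loop apart at all nearby earlier times. The details are in Appendix A.3. ∎

## 8. Remarks and open problems

We have not proved that the singularity is stable under perturbations that are small in $C^\infty$. Theorem 1.2 concerns a much weaker topology. In the plane, the simulations of [15] and [3] suggest stability. In space one should expect an instability. By (2.5), the function $r$ solves $f_{tt}=(\Sigma f_s)_s$, which is the linearized equation for displacements normal to the plane of the loop. Its slope $1/(h+r^2)$ is unbounded as $h\to0$. This mode opens the loop into a helix.

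In our solutions the acceleration blows up, but the velocity and the tension stay bounded. The tension at the centre of the loop tends to zero like $\frac32(T-t)$. Whether the free end of a smooth whip can reach infinite speed in finite time is a separate question, which remains open.

It would also be interesting to know how the motion continues after the corner forms, and whether the chains of [9] select a unique continuation as the number of links grows.

## Appendix A. Longer proofs

### A.1. Proof of Lemma 3.1

Let $v=\sqrt{\sigma_0(p)}$ and $e=u_0(p)$. Choose a skew matrix $\Omega$ with $|\Omega e|=1$ and a nonzero $g\in C_c^\infty(-1,1)$. Put
$$f(\tau,y)=g(y+v\tau)+z\lambda\,g^{(k)}(y-v\tau),\qquad \lambda^{-1}=(2v)^{k+2}\int\big(g^{(k+1)}\big)^2dy .$$
Then $f_{\tau\tau}=v^2f_{yy}$, and
$$q(\tau):=\int\big(v^2f_y^2-f_\tau^2\big)\,dy=4v^2z\lambda\int g'(y+2v\tau)\,g^{(k+1)}(y)\,dy.$$
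In particular $q^{(k)}(0)=z$.

For a parameter $\delta$, consider the state formed by the value and time derivative at $t=0$ of
$$\exp\Big(\delta f\big(\tfrac t\varepsilon,\tfrac{s-p}\varepsilon\big)\Omega\Big)\big(u_0(s)+tu_1(s)\big).$$
It equals $X$ for $|s-p|\ge\varepsilon$. It differs from $X$ by $O(\delta)$ in $L^\infty\times L^1$, and by $O(\delta\varepsilon^{-m-1})$ in $C^m$. Define $X^{\varepsilon,z}$ by taking $\delta=\varepsilon^{(k+1)/2}$. This proves (a).

For (b), keep $\delta$ and $\varepsilon$ independent for now. The system (2.1) is invariant under $t=\varepsilon\tau$, $s=p+\varepsilon y$. In the new variables the state comes from
$$e^{\delta f(\tau,y)\Omega}\big(u_0(p+\varepsilon y)+\varepsilon\tau u_1(p+\varepsilon y)\big),$$
and the jet at $y=-1$ has entries $\big(\varepsilon^j\sigma_j(p-\varepsilon),\,\varepsilon^{j+1}\sigma_j'(p-\varepsilon)\big)$. Both are smooth in $(\varepsilon,\delta,z)$, including at $\varepsilon=0$. Hence so is each entry of the rescaled jet at $y=1$. Expanding it in $\delta$ and undoing the scaling gives
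$$\tilde c_j(p+\varepsilon)=c_j(p+\varepsilon)+\delta\,\dot c_j(p+\varepsilon)+\delta^2\begin{pmatrix}\varepsilon^{-j}&0\\0&\varepsilon^{-j-1}\end{pmatrix}\big(\Lambda_j+O(\varepsilon+|\delta|)\big). \tag{A.1}$$
Here a dot denotes $\partial_\delta$ at $\delta=0$, in the original variables. The vector $\Lambda_j$ is the coefficient of $\delta^2$ in the rescaled problem at $\varepsilon=0$.

*The linear term.* The variation of the state is
$$\dot u_0=\varphi_0\Omega u_0,\qquad \dot u_1=\varphi_0\Omega u_1+\varphi_1\Omega u_0,$$
where $\varphi_0=f(0,\frac{s-p}\varepsilon)$ and $\varphi_1=\varepsilon^{-1}f_\tau(0,\frac{s-p}\varepsilon)$. Fix $p'<p$ and let $\varepsilon<p-p'$. Consider expressions in $\varphi=(\varphi_0,\varphi_1)$ of the form
$$D\varphi(s)+\int_{p'}^s\mathcal K(s,x)\varphi(x)\,dx,$$
where the linear differential operator $D$ and the kernel $\mathcal K$ are smooth and independent of $\varepsilon$.

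This class is closed under differentiation and under multiplication by fixed smooth functions. It is also closed under integration from $p'$, as one sees by integrating by parts, since $\varphi$ vanishes near $p'$. The linearization of (3.1) about the given formal solution is solved by these operations, with zero Cauchy data at $p'$. So every $\dot\sigma_j$ and $\dot\sigma_j'$ belongs to the class. At $s=p+\varepsilon$ the term $D\varphi$ vanishes, and therefore
$$|\dot c_j(p+\varepsilon)|\lesssim\|\varphi\|_{L^1}\lesssim1 .$$

*The quadratic term.* At $\varepsilon=\delta=0$ the rescaled formal solution is $u\equiv e$, $\sigma\equiv v^2$. Keep $\varepsilon=0$ and expand in $\delta$, coefficient by coefficient in $\tau$. Since $u_y$ and $u_\tau$ are $O(\delta)$, we have $Q=O(\delta^2)$, and so $\sigma=v^2+O(\delta^2)$. The first variation of $u$ thus solves the wave equation with speed $v$, which gives
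$$u=e+\delta f\,\Omega e+O(\delta^2).$$
Integrating $\sigma_{yy}=Q$ over $[-1,1]$, we find $\sigma_y(\tau,1)=\delta^2q(\tau)+O(\delta^3)$ as power series in $\tau$. Hence the second component of $\Lambda_k$ is $q^{(k)}(0)=z$.

Now set $\delta^2=\varepsilon^{k+1}$ in (A.1). The linear term tends to zero. The quadratic term tends to zero if $j<k$, and to $(0,z)$ if $j=k$. This proves (b). The mirror statement follows by reflecting $s$ and replacing $z$ by $-z$. ∎

### A.2. Proof of Theorem 6.1

We have $\alpha\Box_\alpha\psi=\alpha\psi_{tt}-\operatorname{div}(\alpha^2\nabla\psi)$, and $|\alpha_t|\lesssim\alpha/h$ by (5.6). Integration by parts on $M$ gives
$$\Big|\frac d{dt}\mathcal E[\psi]^2\Big|\lesssim h^{-1}\mathcal E[\psi]^2+\mathcal E[\psi]\,\|\alpha^{1/2}\Box_\alpha\psi\| .$$
It therefore suffices to show that
$$\|\alpha^{1/2}\Box_\alpha Y^m\phi\|\le Ch^{-1}\mathcal E_m+Ch^{-C}\mathcal N_{m-1}+O(h^\infty). \tag{A.2}$$

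*The case $m=0$.* By (4.1) and (5.6),
$$|R|\lesssim\alpha^{-1}|\phi_t|+\alpha^{-1/2}|\nabla\phi|,$$
so $\|\alpha^{3/2}R\|\lesssim\mathcal E_0$. Also $|\Delta\bar u|+|\nabla u|^2\lesssim\alpha^{-3}$ and $|\bar Q|\lesssim\alpha^{-2}$. Thus (5.2) gives
$$\alpha^{1/2}|S|\lesssim\alpha^{-1}\Big(\alpha^{-3/2}|\beta|+|\nabla\beta|+\alpha^{-1/2}|\phi|+\alpha^{3/2}|R|\Big)+|F| .$$
The expression in parentheses has $L^2$ norm at most $C\mathcal E_0+O(h^\infty)$, by (5.3) and $\alpha^{-1/2}\lesssim h^{-1}\alpha^{1/2}$. Since $\alpha^{-1}\lesssim h^{-1}$, we obtain (A.2).

*The case $m\ge1$.* Expand $\Box_\alpha Y^m\phi=Y^mS+[\Box_\alpha,Y^m]\phi$ by Leibniz's rule. The terms containing a derivative of $\phi$ of order $m+1$ are
$$2\Big(\alpha\sum_i\langle Y_iu,Y^mY_i\phi\rangle-\langle u_t,Y^m\phi_t\rangle\Big)u$$
and terms of the form $(Y\alpha)\Delta Y^{m-1}\phi$. By (5.6), after multiplication by $\alpha^{1/2}$ they are bounded pointwise by
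$$C\alpha^{-1}\sum\big(\alpha^{1/2}|Y^m\phi_t|+\alpha|\nabla Y^m\phi|\big).$$
So they contribute at most $Ch^{-1}\mathcal E_m$. The term $Y^mF$ is $O(h^\infty)$.

To treat the other terms, put $W=(\phi,\phi_t,Y\phi,\beta,Y\beta)$. It is bounded in $C^1(M)$, and $\|W\|_{H^{m-1}}\preceq\mathcal N_{m-1}$ by Lemma 5.1. Each remaining term is a coefficient of size $O(h^{-C})$ times a nonempty product of components of $W$, carrying at most $m$ derivatives in total. There are three cases.

- If the total is at most $m-1$, then (2.4) bounds the product by $C\|W\|_{H^{m-1}}$.
- If the total is $m$ and at least two factors are differentiated, regard two of them as derivatives of $YW$. Then (2.4) at order $m-2$ gives the same bound.
- If all $m$ derivatives fall on one factor, that factor is $\phi$, $\beta$ or $Y\beta$, since the other possibilities were treated above. The product is bounded by $C(\|\phi\|_{H^m}+\|\beta\|_{H^{m+1}})\preceq\mathcal N_{m-1}$.

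This proves (A.2). ∎

### A.3. Proof of Theorem 1.1(iii)

Write $x=s-s_*$ and $\zeta(x)=\operatorname{sgn}(x)e^{-1/|x|}$. Near $x=0$, take the state in $\mathbb R^2\times\mathbb R\subset\mathbb R^d$ given by
$$u_0=\Big(\sqrt{1-\zeta'^2}\;U_0,\ \zeta'\Big),\qquad u_1=(U_1,0).$$
Extend the short arc with tangent $u_0$ to an embedded unit-speed curve of length one, smooth except at the corner. Make it straight near its ends for the whip, and closed for the closed string. Cut $u_1$ off to zero within the short arc. In the closed case, add a normal field away from the corner so that $\int u_1=0$, which is possible by the proof of Lemma 3.2.

This gives a terminal state. The corner is not a cusp, so the curve is bi-Lipschitz. That property survives a small $L^\infty$ change of the tangent. Hence Theorem 7.1, with $\kappa$ small, gives a solution for which $\eta(0,\cdot)$ is injective.

We claim that $\eta(t,\cdot)$ is injective for all $t$ near $0$, which proves (iii) after shortening the time interval. Suppose instead that at times $t_n=-h_n\to0$ the string takes the same value at two different parameters $x_n,x_n'$. We pass to subsequences freely.

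*Location of the double point.* The two parameters have the same limit, because $\eta(t_n,\cdot)\to\eta(0,\cdot)$ uniformly. That limit is $x=0$, because elsewhere the unit tangent is continuous up to $t=0$. Order them so that $x_n<x_n'$.

The average of $u(t_n,\cdot)$ over $[x_n,x_n']$ is zero. Since $u-U$ is flat, the average of $U(t_n,\cdot)$ over this interval tends to zero. Use the scaling of $U$ to normalize $h_n+|x_n|^{2/3}+|x_n'|^{2/3}$ to one, and let $(\hat h,\hat x,\hat x')$ be a limit of the normalized triples.

If $\hat x=\hat x'$, then $U$ is continuous at $(-\hat h,\hat x)\ne(0,0)$, and the averages tend to a unit vector. This is impossible. So $\hat x<\hat x'$, and these parameters give a double point of $\Gamma(-\hat h,\cdot)$. By Section 2.3, $\hat h>0$ and
$$h_n^{-3/2}x_n\to-y_*,\qquad y_n:=h_n^{-3/2}x_n'\to y_*,$$
where $y_*>0$ is determined by $r(-1,y_*)^2=9/2$.

*Separation of the strands.* The third coordinate $\xi$ of $\eta$ solves $\xi_{tt}=(\sigma\xi_x)_x$. It is smooth up to the singular point, because $\xi_x$ is flat there. After subtracting an affine function of $t$, we have $\xi(0,x)=\zeta(x)$ and $\xi_t(0,x)=0$ for small $x$. Put
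$$\xi^n(\tau,y)=\xi(h_n\tau,h_n^{3/2}y),\qquad \sigma^n(\tau,y)=h_n^{-1}\sigma(h_n\tau,h_n^{3/2}y).$$
Then $\xi^n_{\tau\tau}=(\sigma^n\xi^n_y)_y$, and $\sigma^n\to\Sigma$ in $C^\infty$ on compact subsets of $\{\tau\le0\}\setminus\{(0,0)\}$.

Consider the two characteristics $dy/d\tau=\pm\sqrt\Sigma$ starting from $(-1,y_*)$. The right-moving one stays bounded up to $\tau=0$, by (2.6). Along the left-moving one, while $r>0$,
$$\frac{d(r^2)}{d\tau}=\frac{2r(r-\sqrt\Sigma)}{J}=-\frac{3r}{r+\sqrt\Sigma}\ge-\frac32 .$$
So $r^2\ge3$ on it up to $\tau=0$. Consequently, for large $n$, the characteristic triangles of $\sigma^n$ with apex $(-1,y_n)$ and base $\{0\}\times[y_n^-,y_n^+]$ lie in a fixed compact subset of $\{y>0\}$.

Let $\mathcal R^n$ be the Riemann function of this triangle [2, Chapter V]. It solves the same wave equation as $\xi^n$ and equals $(\sigma^n)^{-1/4}$ on the two characteristic sides. It is bounded in $C^1$ uniformly in $n$, because the coefficients converge smoothly and stay positive. Since $\xi^n_\tau=0$ on the base, Riemann's formula reads
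$$2\big((\sigma^n)^{1/4}\xi^n\big)(-1,y_n)=\sum_\pm\big((\sigma^n)^{1/4}\xi^n\big)(0,y_n^\pm)+\int_{y_n^-}^{y_n^+}\big(\mathcal R^n_\tau\,\xi^n\big)(0,y)\,dy .$$
On the base, for some fixed $c>0$,
$$0<\xi^n(0,y)=\exp\big(-h_n^{-3/2}/y\big)\le\xi^n(0,y_n^+)\exp\big(-c\,h_n^{-3/2}(y_n^+-y)\big).$$
The integral is therefore $O(h_n^{3/2})\,\xi^n(0,y_n^+)$, and the positive term at $y_n^+$ dominates it. Hence $\xi(t_n,x_n')>0$ for large $n$.

The same argument on $x<0$, where $\zeta<0$, gives $\xi(t_n,x_n)<0$. The two points thus have different third coordinates, a contradiction. ∎

## References

1. T. Cazenave, Z. Han and Y. Martel, *Blowup on an arbitrary compact set for a Schrödinger equation with nonlinear source term*, arXiv:1906.02983.
2. R. Courant and D. Hilbert, *Methods of Mathematical Physics*, Vol. II, Interscience, 1962.
3. J. Cross, *Self-similar singularity formation in 2D inextensible string*, report, Stony Brook University, 2025.
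4. J. Eggers and M. A. Fontelos, *The role of self-similarity in singularities of partial differential equations*, Nonlinearity 22 (2009), R1–R44.
5. T. Iguchi and M. Takayama, *Well-posedness of the initial boundary value problem for the motion of an inextensible hanging string*, arXiv:2502.16904.
6. T. Iguchi and M. Takayama, *Non-stationary motion of an inextensible closed string*, arXiv:2611.20814.
7. T. McMillen and A. Goriely, *Whip waves*, Physica D 184 (2003), 192–225.
8. F. Merle, *Construction of solutions with exactly k blow-up points for the Schrödinger equation with critical nonlinearity*, Comm. Math. Phys. 129 (1990), 223–240.
9. S. C. Preston, *The motion of whips and chains*, J. Differential Equations 251 (2011), 504–550; arXiv:1105.1944.
10. S. C. Preston, *The geometry of whips*, Ann. Global Anal. Geom. 41 (2012), 281–305.
11. M. Reeken, *Classical solutions of the chain equation I, II*, Math. Z. 165 (1979), 143–169, and 166 (1979), 67–82.
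12. Y. Şengül and D. Vorotnikov, *Generalized solutions for inextensible string equations*, J. Differential Equations 262 (2017), 3610–3641.
13. F. Shao, D. Wei and Z. Zhang, *On blow-up for the supercritical defocusing nonlinear wave equation*, arXiv:2405.19674.
14. M. E. Taylor, *Partial Differential Equations III: Nonlinear Equations*, 2nd ed., Springer, 2011.
15. A. Thess, O. Zikanov and A. Nepomnyashchy, *Finite-time singularity in the vortex dynamics of a string*, Phys. Rev. E 59 (1999), 3637–3640.
16. H. Whitney, *Differentiable even functions*, Duke Math. J. 10 (1943), 159–160.
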